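\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\Lh}{\widehat\Lambda}
\newcommand{\Hs}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\up}{\mathord\uparrow}

\newcommand{\mainthm}{Let $K$ be a Hecke group. A measure $\mu$ on $\T^{2d}$ is a quantum limit of $K$ if and only if
\[ \mu=\sum_{a\in\cA}c_a\,m_a \]
with weights $c_a\geq0$ which have sum $1$ and are constant on the orbits of $K$.}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

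\begin{document}

\begin{center}
{\Large\bf Quantum limits of Hecke eigenfunctions\\[2mm]
on symplectic tori}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{1.5cm}
\noindent
Hecke eigenfunctions of a quantized automorphism of a torus of dimension at least four need not become equidistributed. We determine all their limit measures. They are the Hecke invariant convex combinations of Haar measures on torsion translates of invariant coisotropic subtori. The result allows repeated eigenvalues and Hecke groups of any positive rank, and it puts no restriction on the integers through which the inverse Planck constant tends to infinity.

\vspace*{0.25cm}
\noindent
Keywords: Weil representation, quantum cat maps, arithmetic quantum unique ergodicity, isotropic subspaces

\vspace*{1cm}
\begin{tabular}{rl}
1 & Introduction \\
2 & Definitions \\
3 & Reduction to isotropic subspaces \\
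4 & Weights of the cosets \\
5 & Main theorem
\end{tabular}
\vspace*{0.8cm}

\section{Introduction}

A matrix $A\in\Sp_{2d}(\Z)$ defines an automorphism of the torus $\T^{2d}=\R^{2d}/\Z^{2d}$. If $A$ satisfies a parity condition, the Weil representation attaches to it a unitary operator $U_N(A)$ on the functions on $(\Z/N\Z)^d$. These operators are known as quantum cat maps and go back to \cite{HB}. They are a basic model in quantum chaos, with $1/N$ in the role of Planck's constant.

The operator $U_N(A)$ belongs to a commutative family of Hecke operators. For $d=1$ Kurlberg and Rudnick \cite{KR} proved that the joint eigenfunctions become equidistributed as $N\to\infty$. This property is called arithmetic quantum unique ergodicity. Kelmer \cite{K} showed that for a matrix of any size with distinct eigenvalues it holds exactly when there is no non-zero invariant rational isotropic subspace. This leaves the problem of finding the limit measures when such subspaces exist. In this paper we solve that problem, and we do so without assuming that the eigenvalues are distinct.

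To state the result we need some notation. Let $G\subset\Sp_{2d}$ be a connected commutative algebraic group over $\Q$ such that the trivial representation is not a composition factor of $\C^{2d}$. By a Hecke group we mean an open subgroup $K$ of $G(\Zh)$ whose elements satisfy the parity condition (see Section \ref{sec:def}). The main example comes from a matrix $A$ without eigenvalues $\pm1$ and the group $G_A$ of symplectic matrices which are polynomials in $A$. Every $k\in K$ has a quantization $U_N(k)$. A limit measure of joint eigenfunctions of these operators is called a quantum limit of $K$.

Let $E\subset\Q^{2d}$ be a $G$-invariant isotropic subspace and $\chi:E\cap\Z^{2d}\to\Q/\Z$ a homomorphism. The pairs $a=(E,\chi)$ form a countable set $\cA$, on which $K$ acts with finite orbits. The set
\[ X_a=\{x\in\T^{2d}\mid nx=\chi(n)\text{ for all }n\in E\cap\Z^{2d}\} \]
is a translate of a coisotropic subtorus by a torsion point. Let $m_a$ be its Haar probability measure. For $E=0$ this is the Lebesgue measure on $\T^{2d}$. We prove the following (Theorem \ref{thm:main}).

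\medskip

{\em \mainthm}

\medskip

For example, let $B=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, $A=\left(\begin{smallmatrix}B&0\\0&B^{-1}\end{smallmatrix}\right)$ and $K=G_A(\Zh)$. For a non-zero ideal $\mathfrak a$ of $\Z[B]$ let $\nu_{\mathfrak a}$ be the uniform probability measure on the points of $\T^2$ with annihilator $\mathfrak a$, and let $\lambda$ be the Lebesgue measure on $\T^2$. Then the quantum limits are the countable convex combinations of the measures $\lambda\times\lambda$, $\nu_{\mathfrak a}\times\lambda$ and $\lambda\times\nu_{\mathfrak a}$.

The closest earlier result is Kelmer's. For $A$ with distinct eigenvalues he obtains one of the measures $m_a$ for each $E$ as a quantum limit \cite[Theorem 1]{K}, extending an example of Gurevich and of Nonnenmacher. To our knowledge the set of all limits has not been determined before in any case with such subspaces. The groups $G_A$ considered in \cite{K} have dimension $d$. In our theorem $G$ may have dimension one, in which case joint eigenspaces can have dimension of order $N^{d-1}$. On the other hand \cite{KR} and \cite{K} give a rate of equidistribution, while our result is qualitative.

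Eigenfunctions of the single operator $U_N(A)$ behave differently and are not treated here. Their limits can have atoms \cite{FND}. The supports of these limits are studied in \cite{DJ}, equidistribution for almost all $N$ and for prime powers in \cite{KORS} and \cite{BS}, and elliptic and parabolic matrices in \cite{F}.

The proof runs as follows. The Fourier coefficient of a quantum limit at $n\in\Z^{2d}$ is a limit of matrix coefficients of a translation operator $T_N(n)$. For an eigenfunction we may replace $T_N(n)$ by its average over $K$. Let $E$ be the smallest invariant subspace containing $n$.

If $E$ is not isotropic, we show that the average tends to $0$ in the operator norm (Proposition \ref{prp:noniso}). In \cite{KR} and \cite{K} the matrix coefficients are bounded by a fourth moment, which compares the size of the Hecke group with the dimension of a Hilbert space. We instead expand a high power of the average and sum over all orderings of the factors, so that the commutation phases cancel. Cancellation of random commutation factors is familiar from Speicher's central limit theorem \cite{Sp}.

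If $E$ is isotropic, the average is close to a finite combination of projections $P_N(a)$ with $a\in\cA$ (Proposition \ref{prp:iso}). These projections commute in the limit. They generate an algebra with countable spectrum, and this produces the weights $c_a$ (Proposition \ref{prp:weights}).

For the converse we lift one fixed eigenfunction along an isotropic subgroup and apply the projections $P_N(a)$ to it. The eigenfunction has to be chosen so that none of the projections vanishes (Lemma \ref{lem:visible}). Then all pieces transform with the same character and can be added (Proposition \ref{prp:construct}).

\section{Definitions}\label{sec:def}

Here we fix the notation for the quantization, the Hecke groups and the isotropic lift. The facts about the quantization can be found in \cite[Section 1]{K}.

\medskip

We put $e(z)=e^{2\pi iz}$ and $\Zh=\prod_p\Z_p$. For $z\in\Zh$ the number $e(z/N)$ is defined by reducing $z$ modulo $N$. Integrals over compact groups refer to the Haar probability measure.

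Points of $\T^{2d}$ are columns. Elements of $\Lambda=\Z^{2d}$, $\Lh=\Zh^{2d}$ and $\Q^{2d}$ are rows $n=(n_1,n_2)$ with two blocks of length $d$. The group $\Sp_{2d}$ acts on rows from the right and preserves
\[ \omega(m,n)=m_1\cdot n_2-m_2\cdot n_1 . \]
A subspace is \textit{isotropic} if $\omega$ vanishes on it. For $E\subset\Q^{2d}$ we write $\Lambda_E=E\cap\Lambda$ and denote its closure in $\Lh$ by $\Lh_E$.

Let $\Hs_N=\ell^2((\Z/N\Z)^d)$. For $n\in\Lambda$ we have the unitary operator
\[ (T_N(n)\psi)(y)=e\Big(\frac{n_1\cdot n_2}{2N}+\frac{n_2\cdot y}{N}\Big)\psi(y+n_1). \]
It depends only on $n\bmod 2N$, so it is also defined for $n\in\Lh$. These operators span $\mathrm{End}(\Hs_N)$ and satisfy $T_N(n)^*=T_N(-n)$ and
\begin{align}
T_N(m)T_N(n)&=e\Big(\frac{\omega(m,n)}{2N}\Big)T_N(m+n)=e\Big(\frac{\omega(m,n)}{N}\Big)T_N(n)T_N(m),\label{eq:comm}\\
T_N(Nn)&=(-1)^{Nn_1\cdot n_2}.\label{eq:centre}
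\end{align}
If $n\not\equiv0\bmod N$, then $T_N(n)$ has trace $0$.

Let $\Theta$ be the group of all $k\in\Sp_{2d}(\Zh)$ which preserve $n_1\cdot n_2\bmod 2$. For $k\in\Theta$ there is a unitary operator $U_N(k)$, unique up to a scalar, with
\[ U_N(k)^{-1}T_N(n)U_N(k)=T_N(nk). \]
The choice of the scalar will play no role.

\medskip

Throughout, $G\subset\Sp_{2d}$ is a connected commutative algebraic group over $\Q$ such that the $G$-module $\C^{2d}$ has no trivial composition factor. A \textit{Hecke group} is an open subgroup $K$ of $G(\Zh)$ contained in $\Theta$. Invariant subspaces are always meant with respect to $G$.

Suppose that $A\in\Sp_{2d}(\Z)\cap\Theta$ has no eigenvalue $\pm1$. Let $*$ be the involution of $\Q[A]$ with $A^*=A^{-1}$, and let $G_A$ be the algebraic group given by the equation $BB^*=1$ in this algebra. The involution permutes the local factors of $\C[A]$ in pairs. So $G_A(\C)$ is isomorphic to the unit group of the product of one factor from each pair, and is therefore connected. Since $A\in G_A(\Q)$, there is no trivial composition factor, and the invariant subspaces are those of $A$. Hence every open subgroup of $G_A(\Zh)\cap\Theta$ is a Hecke group.

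A non-zero $\psi\in\Hs_N$ is a \textit{Hecke eigenfunction} if it is an eigenvector of $U_N(k)$ for all $k\in K$. As the $T_N(n)$ span $\mathrm{End}(\Hs_N)$, this is equivalent to
\begin{equation}\label{eq:eigen}
\langle T_N(nk)\psi,\psi\rangle=\langle T_N(n)\psi,\psi\rangle\qquad\text{for all }n\in\Lh,\ k\in K.
\end{equation}
A measure $\mu$ on $\T^{2d}$ is a \textit{quantum limit} of $K$ if there are integers $N_j\to\infty$ and Hecke eigenfunctions $\psi_j\in\Hs_{N_j}$ of norm $1$ such that
\[ \langle T_{N_j}(n)\psi_j,\psi_j\rangle\longrightarrow\widehat\mu(n):=\int e(nx)\,d\mu(x)\qquad\text{for all }n\in\Lambda. \]

\medskip

Let $\cA$ be the set of pairs $a=(E,\chi)$, where $E\subset\Q^{2d}$ is invariant and isotropic and $\chi\in\mathrm{Hom}(\Lambda_E,\Q/\Z)$. The measure $m_a$ from the introduction has the Fourier coefficients
\[ \widehat m_a(n)=\begin{cases}e(\chi(n))&\text{if }n\in\Lambda_E,\\0&\text{otherwise.}\end{cases} \]
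We write $(E,\chi)\leq(E',\chi')$ if $E\subset E'$ and $\chi'$ extends $\chi$. Each $\chi$ extends continuously to $\Lh_E$. The group $K$ acts on $\cA$ by $k(E,\chi)=(E,k\chi)$, where $(k\chi)(n)=\chi(nk)$. This action preserves the partial order. Its orbits are finite, because for a given $E$ there are only finitely many $\chi$ of a given order.

By (\ref{eq:comm}) the map $n\mapsto T_N(n)$ is a representation of $\Lh_E$. So
\[ P_N(a)=\int_{\Lh_E}e(-\chi(n))\,T_N(n)\,dn \]
is the orthogonal projection onto the subspace on which $\Lh_E$ acts by $e(\chi)$. We have
\begin{equation}\label{eq:proj}
\sum_\chi P_N(E,\chi)=1\qquad\text{and}\qquad U_N(k)P_N(a)U_N(k)^{-1}=P_N(ka).
\end{equation}

\medskip

Let $N=RM^2$. The \textit{isotropic lift} $\up_M:\Hs_R\to\Hs_N$ is the isometry given by
\[ (\up_M\xi)(y)=\begin{cases}M^{-d/2}\,\xi(y/M)&\text{if }y\equiv0\bmod M,\\0&\text{otherwise.}\end{cases} \]
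Its image consists of the oldforms of \cite{O}. For the corresponding lift for discriminant forms see \cite{Br}.

\begin{prp}\label{prp:lift}
Let $N=RM^2$, $\xi\in\Hs_R$ and $n\in\Lh$.
\begin{enumerate}[(i)]
\item We have $T_N(Mn)\up_M\xi=\up_MT_R(n)\xi$.
\item If $n\notin M\Lh$, then $\langle T_N(n)\up_M\xi,\up_M\xi\rangle=0$.
\item If $\xi$ is a Hecke eigenfunction, then so is $\up_M\xi$.
\item If $(E,\chi)\in\cA$ and $M\chi=0$, then
\[ \|P_N(E,\chi)\up_M\xi\|^2=M^{-\dim E}\,\|P_R(E,0)\xi\|^2. \]
\end{enumerate}
\end{prp}
\begin{proof}
Statement (i) is read off from the definitions. In (ii) the two functions have disjoint supports unless $n_1\equiv0\bmod M$. In that case $n_2\not\equiv0\bmod M$. The substitution $y\mapsto y+RMw$ multiplies the scalar product by $e(n_2\cdot w/M)$ for any $w\in\Z^d$, so it vanishes. Now (iii) follows from (i), (ii) and (\ref{eq:eigen}). The left side of (iv) equals
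\[ \int_{\Lh_E}e(-\chi(n))\langle T_N(n)\up_M\xi,\up_M\xi\rangle\,dn. \]
By (ii) only $\Lh_E\cap M\Lh=M\Lh_E$ contributes. On this subgroup $\chi$ vanishes, and (i) gives the claim.
\end{proof}

\section{Reduction to isotropic subspaces}

For $n\in\Lambda$ we put
\[ H_N(n)=\int_KT_N(nk)\,dk. \]
By (\ref{eq:eigen}) a Hecke eigenfunction satisfies $\langle T_N(n)\psi,\psi\rangle=\langle H_N(n)\psi,\psi\rangle$. In this section we describe $H_N(n)$ for large $N$. The answer depends on the smallest invariant subspace containing $n$. This subspace is defined over $\Q$, and we denote it by $E(n)\subset\Q^{2d}$.

\begin{lem}\label{lem:span}
The vectors $ng-n$ with $g\in G(\C)$ span $E(n)\otimes\C$.
\end{lem}
\begin{proof}
Their span $W$ is invariant because $(ng-n)g'=(ngg'-n)-(ng'-n)$. The group $G$ acts trivially on $(E(n)\otimes\C)/W$, so this quotient is $0$.
\end{proof}

We also need cancellation in complete exponential sums. The following lemma is of a standard type. We include a proof because we need it for all moduli.

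\begin{lem}\label{lem:sums}
Let $G'\subset\GL_s$ be a connected algebraic group over $\Q$ and $K'$ an open subgroup of $G'(\Zh)$. Let $f_1,\dots,f_r$ be integral polynomials in the matrix entries such that $1,f_1,\dots,f_r$ are linearly independent on $G'$. Put $f_b=\sum b_if_i$. Then
\[ I=\int_{K'}e(f_b(k)/M)\,dk \]
tends to $0$ as $M\to\infty$, uniformly for $b\in\Z^r$ with $\gcd(b_1,\dots,b_r,M)=1$.
\end{lem}
\begin{proof}
A connected linear algebraic group over $\Q$ is unirational \cite[Theorem 18.2]{Bo}. In particular $G'(\Q)$ is Zariski dense. Let $\varphi$ be a dominant rational map from an affine space to $G'$, and let $z$ be a rational point at which its differential is surjective. With the standard basis vectors $e_j$ put $\gamma_j(t)=\varphi(z)^{-1}\varphi(z+te_j)$. These are finitely many rational curves in $G'$ with $\gamma_j(0)=1$, and their tangent vectors at $0$ span the Lie algebra. Define
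\[ D_jf(g)=\frac{d}{dt}\Big|_{t=0}f(g\gamma_j(t)). \]
If $b\neq0$ has entries in a field of characteristic $0$, then $f_b$ is not constant on $G'$. Hence some $D_jf_b$ does not vanish identically on $G'$. For a prime $p$ and $l\geq1$ let
\[ \beta_p(l)=\sup_b\,\min_j\,\vol\{g\in G'(\Z_p)\mid D_jf_b(g)\in p^l\Z_p\}, \]
where $b$ runs over the primitive vectors of $\Z_p^r$.

For fixed $p$ we have $\beta_p(l)\to0$ as $l\to\infty$. Otherwise, by compactness of the set of primitive vectors, there would be a primitive $b$ such that the zero set of every $D_jf_b$ in $G'(\Z_p)$ has positive measure. But a proper closed subvariety of $G'$ has measure $0$.

We also have $\beta_p(1)=O(1/p)$. To see this choose finitely many $g_i\in G'(\Q)$ such that the linear map $b\mapsto(D_jf_b(g_i))_{i,j}$ is injective. For large $p$ it stays injective modulo $p$. So for primitive $b$ some $D_jf_b$ does not vanish identically on the reduction of $G'$. For large $p$ this reduction is a smooth connected group, and $G'(\Z_p)$ maps onto its group of $\F_p$-points. By the Lang--Weil estimates \cite{LW} there are $(1+o(1))p^{\dim G'}$ such points, and $O(p^{\dim G'-1})$ of them lie on a proper closed subvariety of bounded degree. This proves the bound.

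Now let $p^l$ be the largest prime power dividing $M$. It tends to infinity with $M$. By the Chinese remainder theorem the integrand of $I$ is the product of $e(f_{b'}(k_p)/p^l)$ and a factor which does not depend on the component $k_p$. Here $b'\in\Z_p^r$ is primitive. The group $K'$ contains an open subgroup $K_p$ of $G'(\Z_p)$, with $K_p=G'(\Z_p)$ for large $p$. We may replace $k_p$ by $k_p\gamma_j(t)$ and average over any set of $t$ with $\gamma_j(t)\in K_p$.

There are integers $c_p\geq0$, with $c_p=0$ for large $p$, such that for $t\in p^{c_p+1}\Z_p$ and $g\in G'(\Z_p)$ we have $\gamma_j(t)\in K_p$ and
\[ f_{b'}(g\gamma_j(t))\equiv f_{b'}(g)+tD_jf_{b'}(g)\mod p^{-c_p}t^2\Z_p. \]
Suppose that $c_p<h<l$ and $2h\geq l+c_p$. Then the average over $t\in p^h\Z_p$ vanishes unless $D_jf_{b'}(k_p)\in p^{l-h}\Z_p$. Choosing the best $j$ we obtain
\[ |I|\leq[G'(\Zh):K']\,\beta_p(l-h). \]
For fixed $p$ and $l\to\infty$ we take $h=\lceil(l+c_p)/2\rceil$ and find $I\to0$. For large $p$ and $l\geq2$ we take $h=l-1$ and find $I=O(1/p)$.

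Finally let $p$ be large and $l=1$. We have $\gamma_j(t)\in G'(\Z_p)$ for all but $O(1)$ of the integers $0\leq t<p$, and we average over these. If $D_jf_{b'}(k_p)\notin p\Z_p$, then $t\mapsto f_{b'}(k_p\gamma_j(t))$ reduces to a non-constant rational function $\phi$ of bounded degree over $\F_p$. For such a function Weil's bound states that $\sum_te(\phi(t)/p)=O(\sqrt p)$, the poles being omitted (see \cite{MM}). For a suitable $j$ the remaining $k$ have measure $O(1/p)$. So $I=O(p^{-1/2})$. The three cases together prove the lemma.
\end{proof}

Now we can treat the frequencies which lie in no invariant isotropic subspace.

\begin{prp}\label{prp:noniso}
If $E(n)$ is not isotropic, then $\|H_N(n)\|\to0$ as $N\to\infty$.
\end{prp}
\begin{proof}
It suffices to show this for the self-adjoint operators
\[ S=\tfrac12\big(\zeta H_N(n)+\bar\zeta H_N(n)^*\big),\qquad\zeta\in\{1,i\}. \]
Fix $r\geq2$. Choose $k_1,\dots,k_r\in K$ and signs $\epsilon_1,\dots,\epsilon_r$ independently and uniformly at random. Put $v_i=\epsilon_ink_i$ and $Y_i=\zeta^{\epsilon_i}T_N(v_i)$. The $Y_i$ are independent unitary operators with mean $S$. Hence
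\[ S^r=\Ex\,[Y_{\sigma(1)}\cdots Y_{\sigma(r)}] \]
for every permutation $\sigma$. Let $J(\sigma)$ be the set of pairs $i<j$ such that $j$ precedes $i$ in the sequence $\sigma(1),\dots,\sigma(r)$. By (\ref{eq:comm})
\[ Y_{\sigma(1)}\cdots Y_{\sigma(r)}=z_\sigma Y_1\cdots Y_r,\qquad z_\sigma=\prod_{(i,j)\in J(\sigma)}e(-\omega(v_i,v_j)/N). \]
Averaging over $\sigma$ and applying the Cauchy--Schwarz inequality we get
\begin{equation}\label{eq:moment}
\|S\|^{2r}=\|S^r\|^2\leq\Big(\Ex\,\Big|\frac1{r!}\sum_\sigma z_\sigma\Big|\Big)^2\leq\frac1{r!^2}\sum_{\sigma,\tau}\Ex\,[z_\sigma\bar z_\tau].
\end{equation}

Consider the functions $f_{ij}=\omega(ng_i,ng_j)$, $i<j$, on $G^r$. Suppose that $\sum\lambda_{ij}f_{ij}$ is constant. Taking a difference in the variable $g_i$ and then in the variable $g_j$ gives
\[ \lambda_{ij}\,\omega(ng-n,ng'-n)=0\qquad\text{for all }g,g'\in G(\C). \]
Since $E(n)$ is not isotropic, Lemma \ref{lem:span} implies $\lambda_{ij}=0$. So Lemma \ref{lem:sums} applies to $G^r$, $K^r$ and the $f_{ij}$.

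If $\sigma\neq\tau$, then $J(\sigma)\neq J(\tau)$. For fixed signs we therefore have $z_\sigma\bar z_\tau=e(\sum b_{ij}f_{ij}/N)$ with $b_{ij}\in\{0,\pm1\}$ not all zero. It follows that $\Ex\,[z_\sigma\bar z_\tau]\to0$. Only the $r!$ diagonal terms of (\ref{eq:moment}) survive, so that
\[ \limsup_{N\to\infty}\|S\|\leq r!^{-1/2r}. \]
The right side tends to $0$ as $r\to\infty$.
\end{proof}

For the remaining frequencies we have

\begin{prp}\label{prp:iso}
Suppose that $E=E(n)$ is isotropic. Then
\[ H_N(n)=\sum_\chi h(\chi)P_N(E,\chi)\qquad\text{with}\qquad h(\chi)=\int_Ke(\chi(nk))\,dk. \]
For every $\varepsilon>0$ there are only finitely many $\chi$ with $|h(\chi)|\geq\varepsilon$.
\end{prp}
\begin{proof}
Since $nk\in\Lh_E$, the formula follows from (\ref{eq:proj}). For the second assertion we may assume $n\neq0$. Choose a basis $u_1,\dots,u_r$ of $\Lambda_E$ and write $ng=\sum f_i(g)u_i$ for $g\in G$. The basis extends to a basis of $\Lambda$, so the $f_i$ are integral linear forms in the entries of $g$. By Lemma \ref{lem:span} no non-trivial linear combination of them is constant on $G$. If $\chi$ has order $M$, then $\chi(u_i)=b_i/M$ with $\gcd(b_1,\dots,b_r,M)=1$. So by Lemma \ref{lem:sums} we have $h(\chi)\to0$ as the order of $\chi$ tends to infinity.
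\end{proof}

\section{Weights of the cosets}

By the previous section a quantum limit is determined by the asymptotic lengths of the vectors $P_N(a)\psi$. We first show that these lengths come from a probability distribution on $\cA$. Then we construct eigenfunctions for a given distribution.

\subsection*{The weights of a sequence}

The projections multiply according to the following rule.

\begin{lem}\label{lem:product}
Let $a=(E,\chi)$ and $a'=(E',\chi')$ be in $\cA$.
\begin{enumerate}[(i)]
\item If $E+E'$ is isotropic, then $P_N(a)P_N(a')=\sum_bP_N(b)$, where $b$ runs over the finitely many pairs $(E+E',\chi'')$ with $b\geq a$ and $b\geq a'$.
\item Otherwise $\|P_N(a)P_N(a')\|\to0$ as $N\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
In the first case we decompose $\Hs_N$ under $\Lh_{E+E'}$. The sum is finite because $\Lambda_E+\Lambda_{E'}$ has finite index in $\Lambda_{E+E'}$.

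In the second case there are $n\in\Lambda_E$ and $n'\in\Lambda_{E'}$ with $s=\omega(n,n')\neq0$. Let $\phi$ and $\phi'$ be unit vectors in the images of $P_N(a)$ and $P_N(a')$. By (\ref{eq:comm}) the vectors $T_N(jn')\phi$ with $0\leq j<N/\gcd(N,s)$ are eigenvectors of $T_N(n)$ with distinct eigenvalues. So they are orthonormal. Their scalar products with $\phi'$ all have absolute value $|\langle\phi,\phi'\rangle|$. Bessel's inequality gives $|\langle\phi,\phi'\rangle|^2\leq|s|/N$.
\end{proof}

\begin{prp}\label{prp:weights}
Let $N_j\to\infty$ and let $\psi_j\in\Hs_{N_j}$ be unit vectors such that $w(a)=\lim_j\|P_{N_j}(a)\psi_j\|^2$ exists for all $a\in\cA$. Then there are unique numbers $c_b\geq0$ with sum $1$ such that
\begin{equation}\label{eq:weights}
w(a)=\sum_{b\geq a}c_b\qquad\text{for all }a\in\cA.
\end{equation}
If the $\psi_j$ are Hecke eigenfunctions, then $w$ and $c$ are constant on the orbits of $K$.
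\end{prp}
\begin{proof}
Consider the $C^*$-algebra of bounded sequences of operators on the spaces $\Hs_{N_j}$ modulo the sequences which tend to $0$ in norm. Let $p_a$ be the class of $(P_{N_j}(a))_j$. We have $p_{(0,0)}=1$. By Lemma \ref{lem:product} the linear span of the $p_a$ is a commutative $*$-subalgebra. Let $\mathcal C$ be its closure. The limit of the vector states of the $\psi_j$ is a state on $\mathcal C$ with value $w(a)$ at $p_a$. It is given by a probability measure on the set of characters of $\mathcal C$.

Let $\tau$ be a character and $\mathcal F=\{a\mid\tau(p_a)=1\}$. By Lemma \ref{lem:product} any two elements of $\mathcal F$ have an upper bound in $\mathcal F$. Choose $b=(E,\chi)\in\mathcal F$ with $\dim E$ maximal. The only element of $\mathcal F$ which is $\geq b$ is $b$ itself, so every $a\in\mathcal F$ satisfies $a\leq b$. Conversely $a\leq b$ implies $p_ap_b=p_b$ and hence $a\in\mathcal F$. So $\mathcal F=\{a\mid a\leq b\}$, and $\tau\mapsto b$ embeds the set of characters into the countable set $\cA$. Let $c_b$ be the mass of the character belonging to $b$, and let $c_b=0$ if there is no such character. Then (\ref{eq:weights}) holds.

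The formula $c_a=w(a)-\sum_{b>a}c_b$ shows by descending induction on the dimension that $c$ is unique. For Hecke eigenfunctions (\ref{eq:proj}) gives $w(ka)=w(a)$, and by uniqueness $c_{ka}=c_a$.
\end{proof}

\subsection*{Eigenfunctions with prescribed weights}

A sum of Hecke eigenfunctions is again an eigenfunction only if their eigenvalues agree. We will therefore obtain all summands from a single vector, which is provided by the next lemma.

\begin{lem}\label{lem:visible}
Let $\mathcal E$ be a finite set of invariant isotropic subspaces of $\Q^{2d}$. There are an integer $R$ and a Hecke eigenfunction $\eta\in\Hs_R$ with $P_R(E,0)\eta\neq0$ for all $E\in\mathcal E$.
\end{lem}
\begin{proof}
The space $\Hs_1$ has dimension one, so by Proposition \ref{prp:lift} (iii) there is a Hecke eigenfunction in $\Hs_4$. Since $K$ is commutative, the commutator of two operators $U_4(k)$ is a scalar. It fixes this eigenfunction and hence equals $1$. So the $U_4(k)$ commute.

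Let $F\subset\Q^{2d}$ be maximal among the invariant isotropic subspaces. By (\ref{eq:centre}) the operator $T_4(n)$ is the identity for $n\equiv0\bmod4$, and otherwise it has trace $0$. So $P_4(F,0)$ has positive trace. Its image is stable under the $U_4(k)$ and therefore contains a Hecke eigenfunction $\xi$. For an integer $M$, to be chosen below, put
\[ R=4M^2\qquad\text{and}\qquad\eta=P_R(F,0)\up_M\xi. \]
By Proposition \ref{prp:lift} and (\ref{eq:proj}) this vector is non-zero and a Hecke eigenfunction.

Let $E\in\mathcal E$. The space $F+(E\cap F^\bot)$ is invariant and isotropic, so $E\cap F^\bot=E\cap F$ by the maximality of $F$. Thus the map $\Lambda_E\to\mathrm{Hom}(\Lambda_F,\Z)$ given by $\omega$ has kernel $\Lambda_{E\cap F}$. Let $D$ be a positive common multiple of the non-zero elementary divisors of these maps for all $E\in\mathcal E$, and take $M=2D$. Then the open subgroup
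\[ \Gamma=\{n\in\Lh_E\mid\omega(n,\Lambda_F)\subset R\,\Zh\} \]
is contained in $\Lh_{E\cap F}+(R/D)\Lh_E=\Lh_{E\cap F}+8M\Lh_E$.

Let $n\in\Gamma$ and write $n=f+8Mu$ accordingly. Then $T_R(n)=T_R(8Mu)T_R(f)$ and $T_R(f)\eta=\eta$. Since $\omega(8Mu,\Lambda_F)\subset R\,\Zh$, the operator $T_R(8Mu)$ commutes with $P_R(F,0)$. It fixes $\up_M\xi$ by Proposition \ref{prp:lift} (i), because $T_4(8u)=1$. So $T_R(n)\eta=\eta$.

If $n\in\Lh_E\setminus\Gamma$, then for some $f\in\Lambda_F$ the vector $T_R(n)\eta$ is an eigenvector of $T_R(f)$ with an eigenvalue different from $1$. So it is orthogonal to $\eta$. Altogether
\[ \langle P_R(E,0)\eta,\eta\rangle=\int_{\Lh_E}\langle T_R(n)\eta,\eta\rangle\,dn=\frac{\|\eta\|^2}{[\Lh_E:\Gamma]}>0.\qedhere \]
\end{proof}

\begin{prp}\label{prp:construct}
Let $\mathcal S\subset\cA$ be finite and stable under $K$. Let $c_a\geq0$ for $a\in\mathcal S$ be weights with sum $1$ which are constant on the orbits. Then $\sum c_am_a$ is a quantum limit of $K$.
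\end{prp}
\begin{proof}
Take $\eta\in\Hs_R$ from Lemma \ref{lem:visible} for the subspaces occurring in $\mathcal S$. Let $M$ tend to infinity through multiples of the orders of all $\chi$ occurring in $\mathcal S$, and put $N=RM^2$. By Proposition \ref{prp:lift} (iv) we can define
\[ \phi_a=\frac{P_N(a)\up_M\eta}{\|P_N(a)\up_M\eta\|}\qquad\text{and}\qquad\psi=\sum_{a\in\mathcal S}\sqrt{c_a}\,\phi_a. \]
Let $k\in K$ and $U_N(k)\up_M\eta=\lambda\up_M\eta$. Then $U_N(k)\phi_a=\lambda\phi_{ka}$ by (\ref{eq:proj}), and hence $U_N(k)\psi=\lambda\psi$. We will show that for fixed $m\in\Lambda$
\begin{equation}\label{eq:cross}
\langle T_N(m)\phi_a,\phi_b\rangle\longrightarrow\begin{cases}\widehat m_a(m)&\text{if }a=b,\\0&\text{if }a\neq b.\end{cases}
\end{equation}
For $m=0$ this gives $\|\psi\|\to1$. So $\psi/\|\psi\|$ is a Hecke eigenfunction for large $M$, and it has the required limit.

First let $a=b=(E,\chi)$. For $m\in E$ the scalar product is $e(\chi(m))$. If $m\notin E^\bot$ and $N$ is large, then by (\ref{eq:comm}) the vectors $T_N(m)\phi_a$ and $\phi_a$ belong to different characters of $\Lh_E$, so they are orthogonal. If $m\in E^\bot\setminus E$, then $T_N(m)$ commutes with $P_N(a)$, and the scalar product is a multiple of
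\[ \int_{\Lh_E}e(-\chi(n))\langle T_N(m+n)\up_M\eta,\up_M\eta\rangle\,dn. \]
The image of $m$ in the free abelian group $\Lambda/\Lambda_E$ is non-zero, so for large $M$ it is not divisible by $M$. Then the integrand vanishes by Proposition \ref{prp:lift} (ii).

Now let $a=(E,\chi)$ and $b=(E',\chi')$ be different. Exchanging them and replacing $m$ by $-m$ if necessary, we may assume that $a\not\leq b$. Then there is an $n\in\Lambda_E$ such that either $n\notin E'$ or $\chi'(n)\neq\chi(n)$. For $J\geq1$ put
\[ Q=\frac1J\sum_{j=0}^{J-1}e(-j\chi(n))T_N(jn),\qquad q(x)=\frac1J\sum_{j=0}^{J-1}e(j(nx-\chi(n))). \]
We have $Q\phi_a=\phi_a$, and $\|T_N(m)Q-QT_N(m)\|\to0$ by (\ref{eq:comm}). Together with the case already treated this gives
\[ \limsup_{M\to\infty}|\langle T_N(m)\phi_a,\phi_b\rangle|^2\leq\lim_{M\to\infty}\langle QQ^*\phi_b,\phi_b\rangle=\int|q|^2\,dm_b. \]
If $n\notin E'$, the integral equals $1/J$. Otherwise it equals $|J^{-1}\sum_{j<J}z^j|^2$ with $z=e(\chi'(n)-\chi(n))\neq1$. In both cases it tends to $0$ as $J\to\infty$. This proves (\ref{eq:cross}).
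\end{proof}

\section{Main theorem}

Combining the last two sections we obtain the classification.

\begin{thm}\label{thm:main}
\mainthm
\end{thm}
\begin{proof}
Let $\psi_j\in\Hs_{N_j}$ be Hecke eigenfunctions of norm $1$ with $N_j\to\infty$. Since $\cA$ is countable, we can pass to a subsequence to which Proposition \ref{prp:weights} applies. Let $w$ and $c$ be as in that proposition. We claim that
\begin{equation}\label{eq:limit}
\langle T_{N_j}(n)\psi_j,\psi_j\rangle=\langle H_{N_j}(n)\psi_j,\psi_j\rangle\longrightarrow\sum_{b\in\cA}c_b\,\widehat m_b(n)
\end{equation}
for all $n\in\Lambda$. If $E=E(n)$ is not isotropic, the left side tends to $0$ by Proposition \ref{prp:noniso}, and every $\widehat m_b(n)$ is $0$.

Let $E$ be isotropic. We have $\sum_\chi\|P_{N_j}(E,\chi)\psi_j\|^2=1$ and $\sum_\chi w(E,\chi)\leq1$. So by Proposition \ref{prp:iso} the left side of (\ref{eq:limit}) tends to
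\[ \sum_\chi h(\chi)w(E,\chi)=\int_K\sum_\chi e((k\chi)(n))\,w(E,\chi)\,dk=\sum_\chi e(\chi(n))\,w(E,\chi), \]
where we used that $w$ is invariant under $K$. An invariant subspace contains $n$ if and only if it contains $E$. Inserting (\ref{eq:weights}) we therefore get the right side of (\ref{eq:limit}). This shows that every quantum limit has the stated form.

Conversely let $\mu=\sum c_am_a$ be as in the theorem. The orbits of $K$ on $\cA$ are finite, so $\mu$ is a weak limit of measures of the kind considered in Proposition \ref{prp:construct}. By a diagonal argument a weak limit of quantum limits is again a quantum limit.
\end{proof}

The proof shows that every sequence of normalized Hecke eigenfunctions with $N\to\infty$ has a subsequence with a quantum limit. We get the following extension of \cite[Theorem 2]{K}.

\begin{cor}\label{cor:que}
All sequences of Hecke eigenfunctions become equidistributed if and only if $\Q^{2d}$ has no non-zero invariant isotropic subspace. In any case a quantum limit has no atoms, and its support contains a translate of a subtorus of dimension at least $d$.
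\end{cor}

For repeated eigenvalues the criterion depends on the arithmetic of a hermitian form.

\begin{cor}
Let $B\in\mathrm{SL}_2(\Z)$ be hyperbolic and preserve $n_1n_2\bmod2$, and let $L$ be the real quadratic field generated by its eigenvalues. Let $A$ be the symplectic direct sum of $d$ copies of $B$, and let $K\subset G_A(\Zh)$ be a Hecke group. The Lebesgue measure is the only quantum limit of $K$ if and only if $d=1$, or $d=2$ and $-1$ is not a norm from $L$.
\end{cor}
\begin{proof}
We identify $\Q^{2d}$ with $L^d$ such that $A$ acts as a scalar. Then $\omega(x,y)=\mathrm{Tr}_{L/\Q}(\delta\sum x_i\bar y_i)$ for some $\delta\neq0$ with $\bar\delta=-\delta$. The invariant subspaces are the $L$-subspaces, and the line $Lx$ is isotropic if and only if $\sum x_i\bar x_i=0$. For $d=1$ this equation has no non-zero solution. For $d=2$ it has one if and only if $-1$ is a norm. For $d\geq3$ its left side is an indefinite rational quadratic form in at least six variables, which represents $0$ by Meyer's theorem. Now we apply Corollary \ref{cor:que}.
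\end{proof}

The eigenfunctions in Proposition \ref{prp:construct} were constructed for special values of $N$. Some restriction of this kind is necessary.

\begin{cor}
If $\mu$ is a quantum limit along a sequence of primes, then $\mu$ is a convex combination of the measures $m_{(E,\chi)}$ with $\chi(n)=n_1\cdot n_2/2\bmod1$.
\end{cor}
\begin{proof}
Take the weights from the proof of Theorem \ref{thm:main}. If $c_{(E,\chi)}>0$, then $P_N(E,\chi)\neq0$ for infinitely many odd primes $N$. For these (\ref{eq:centre}) gives $N\chi(n)=n_1\cdot n_2/2\bmod1$ on $\Lambda_E$. Choosing $N$ prime to the order of $\chi$ we find $2\chi=0$, and hence $N\chi=\chi$.
\end{proof}

Finally we compare our Hecke groups with those of \cite{KR} and \cite{K}. There the operators are attached to the solutions of $BB^*=1$ in $\Z[A]$ modulo $N$ or $2N$, subject to a congruence condition at $2$. Let $K$ be generated by $A$ and the projective limit of these finite groups. It is a Hecke group for $G_A$, and eigenfunctions in the sense of these papers are Hecke eigenfunctions for $K$.

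At finitely many primes there can be solutions which do not lift to $K$. They do not change the set of quantum limits. Indeed, in Proposition \ref{prp:construct} let $l$ be a common multiple of $2R$ and the orders of the $\chi$. If $M$ is divisible by a suitable fixed integer, then by compactness every solution $B$ modulo $2N$ is congruent modulo $l$ to some $k\in K$. By Proposition \ref{prp:lift} (i) and (ii) the vector $\up_M\eta$ is then an eigenvector of $U_N(B)$, and $U_N(B)$ permutes the projections $P_N(a)$, $a\in\mathcal S$, in the same way as $U_N(k)$. So $\psi$ is an eigenvector of $U_N(B)$, and Theorem \ref{thm:main} holds for these Hecke operators as well.

\end{document}
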